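\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\e}{\mathrm e}
\newcommand{\Ent}{\mathrm H}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\ba}{\mathbf a}
\newcommand{\bi}{\mathbf i}
\newcommand{\bt}{\mathbf t}
\newcommand{\bw}{\mathbf w}
\newcommand{\bX}{\mathbf X}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bze}{\boldsymbol\zeta}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Sums of forms in polynomially many variables]{The Hasse principle for sums of forms in polynomially many variables}
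\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hasse principle and weak approximation for every smooth form of large degree $d$ in $n\geq d^{5/\varepsilon}$ variables that is a sum of forms in disjoint sets of at most $n/d^{\varepsilon}$ variables. Nothing is assumed about the shape of the summands. Earlier methods need either exponentially many variables or at least about $d$ summands. The main tool is an entropy substitute for Weyl differencing, which shows that any smooth form in polynomially many variables takes nearly as many values as possible modulo certain very large integers. Applications include Waring's problem for forms and prime values.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many Diophantine questions ask which integers are values of a form with no special shape. The Hasse principle is the case of the value $0$, and one can equally ask for primes, perfect powers or the elements of any given set. Destagnol and Sofos~\cite{DS24} treated these questions together, by computing the average of a general arithmetic function over the values of a smooth form of degree $d$ in $n>2^d(d-1)$ variables. The condition comes from the theorem of Birch~\cite{Birch}. For the Hasse principle it was relaxed by Browning--Prendiville~\cite{BP}, and recently to $n\geq 2^{d+1}-3$ by Diao--Wurzinger~\cite{DW}.

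One expects a number of variables linear in $d$ to be enough, and a central problem is to replace $2^d$ by a power of $d$. Over $\mathbb F_q(t)$, with $q$ large and characteristic greater than $d$, this was done by Hase-Liu~\cite{HL}. Over $\Q$, polynomial bounds are classical for diagonal forms, where the methods of Waring's problem need about $d\log d$ variables; see~\cite{Vaughan} and~\cite{BW}. These methods also apply to a sum
\begin{equation}\label{eq:split}
F(\bx)=f_1(\bx_1)+\cdots+f_s(\bx_s)
\end{equation}
of forms in disjoint sets of variables, since each summand can be restricted to a line. Sums of this kind have been studied by Wooley~\cite{Woo99}, Browning~\cite{Bro} and Theorin Johansson~\cite{TJ}, among others. When $d$ is large, however, a summand in polynomially many variables has so far been worth little more than a single $d$-th power.

We show that such a summand can do the work of $d^{1-\varepsilon}$ powers. This gives the Hasse principle for~\eqref{eq:split} with polynomially many variables and only $d^{\varepsilon}$ summands. We fall short of the general problem in two respects. We cannot remove the hypothesis that $F$ splits, and we obtain the existence and density of solutions rather than an asymptotic formula. Theorems~\ref{thm:res} and~\ref{thm:sparse} need no splitting.

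To explain the method, let $\bx$ run over a box of side $P$ and consider $f(\bx)$ modulo $Q$. For $Q\leq P$ this is a problem about complete residue systems. For $Q$ of size $P^u$, differencing needs about $2^u$ variables. Now suppose that $Q=M^uq$, with $M,q\leq P$ coprime, and look at
\[
f(\bx+Mt_1\by_1+\cdots+Mt_k\by_k)
\]
as a polynomial in $t_1,\dots,t_k$. Modulo $M^u$ it has degree less than $u$, so it is described by about $u^{k+1}$ digits in base $P$. Modulo $q$ it has about $d^k$ independent coefficients, provided that $f$ has that many variables. If $u^{k+1}$ is much smaller than $d^k$, then the residue of $f(\bx)$ modulo $M^u$ can reveal very little about its residue modulo $q$. The cost is $d^k$ variables in place of $2^u$.

\subsection{The general result}
All forms have integer coefficients. A form is \emph{smooth} if its gradient has no non-zero complex zero. It has \emph{good reduction} at $p$ if the same holds over $\overline{\mathbb F}_p$. A \emph{box} is a product of compact intervals of positive length. For integers $k\geq1$ and $2\leq u<d$ we put
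\begin{equation}\label{eq:Nrho}
N=\binom{d-1+k}{k}\leq d^k,\qquad \rho=\frac1N\binom{u+k}{k+1}.
\end{equation}
Note that $\rho\ll_k u^{k+1}/d^k$.

\begin{theorem}\label{thm:res}
Let $k\geq 1$ and $2\leq u<d$, and let $f$ be a smooth form of degree $d$ in $n\geq N$ variables. Fix a box $\mathcal B\subset\R^n$ and $W\in\N$, and let $P$ be large. Let $m_1,\dots,m_u\leq P^{1/u}$ be powers of distinct primes, each of these primes exceeding $\log P$, and put $Q=(m_1\cdots m_u)^u$. Then for every $\ba\in\Z^n$ we have
\[
\#\{f(\bx)\bmod Q:\ \bx\in\Z^n\cap P\mathcal B,\ \bx\equiv\ba \bmod W\}\gg QP^{-u\rho},
\]
where the implied constant depends only on $f,k,\mathcal B$ and $W$.
\end{theorem}

The modulus $Q$ may be as large as $P^u$. Our main theorem is deduced by letting the summands of~\eqref{eq:split} control successive blocks of digits of $F(\bx)$.

\begin{definition}\label{def:close}
Let $F$ be a smooth form of degree $d$ in $n$ variables. A \emph{local datum} $\bxi$ for $F$ consists of a finite set $S$ of primes, containing all $p\leq d^6$ and all primes of bad reduction, together with non-zero vectors $\bxi_p\in\Z_p^n$ for $p\in S$ and $\bxi_\infty\in\R^n$. Given $P\geq1$ and $\eta>0$, we say that $\bx\in\Z^n$ is \emph{$\eta$-close to $\bxi$} if
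\[
|\bx-\bxi_p|_p\leq\eta\quad(p\in S),\qquad |P^{-1}\bx-\bxi_\infty|\leq\eta,
\]
in the maximum norms. We say that $\nu\in\Z$ is \emph{$\eta$-close to $F(\bxi)$} if
\[
|\nu-F(\bxi_p)|_p\leq\eta\quad(p\in S),\qquad |P^{-d}\nu-F(\bxi_\infty)|\leq\eta.
\]
\end{definition}

\begin{theorem}\label{thm:general}
Let $k,r\geq1$ and $2\leq u<d$ be integers such that
\begin{equation}\label{eq:cond}
\Bigl(1-\frac ud\Bigr)^r+\rho<\frac1{12d^3}.
\end{equation}
Let $F$ be a smooth form of degree $d$ of the shape~\eqref{eq:split}, in which at least $2r+1$ summands have at least $\max\{N,3d\}$ variables each. Then for every local datum $\bxi$ and every $\eta>0$ there are $\eta'>0$ and $P_0$ with the following property. If $P\geq P_0$ and $\nu\in\Z$ is $\eta'$-close to $F(\bxi)$, then $F(\bx)=\nu$ has a solution $\bx\in\Z^n$ that is $\eta$-close to $\bxi$.
\end{theorem}

\begin{remark}
Shifting by multiples of a factor of the modulus is the idea behind the $q$-analogue of van der Corput's method, used for forms by Heath-Brown~\cite{HB} and in~\cite{DW}. We replace the repeated use of Cauchy's inequality by one count of coefficients. The count is similar in spirit to the reconstruction argument of Ta-Shma--Zuckerman--Safra~\cite{TZS}. The passage from Theorem~\ref{thm:res} to Theorem~\ref{thm:general} follows the classical method of diminishing ranges, in $p$-adic form, and Vinogradov's treatment of the minor arcs; see~\cite[Chapters 5 and 6]{Vaughan}.
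\end{remark}

\subsection{A more accessible version}
The numerical conditions in Theorem~\ref{thm:general} hold for the following class of forms.

\begin{definition}\label{def:split}
Let $0<\varepsilon\leq1$. A form of degree $d$ in $n$ variables is \emph{$\varepsilon$-split} if it has the shape~\eqref{eq:split} with no summand in more than $n/d^{\varepsilon}$ variables.
\end{definition}

\begin{theorem}\label{thm:hasse}
For every $0<\varepsilon\leq1$ there is $d_0(\varepsilon)$ with the following property. Let $F$ be a smooth $\varepsilon$-split form of degree $d\geq d_0(\varepsilon)$ in
\[
n\geq d^{5/\varepsilon}
\]
variables. Then the projective hypersurface $F=0$ satisfies the Hasse principle and weak approximation over $\Q$.
\end{theorem}

For example, $F$ may be a sum of $\lceil\sqrt d\,\rceil$ arbitrary smooth forms in $d^{10}$ variables each. We prove Theorem~\ref{thm:hasse} in \S\ref{ss:hasse}.

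\subsection{Waring's problem for forms}
Theorem~\ref{thm:general} has no exceptional set of integers $\nu$.

\begin{theorem}\label{thm:waring}
Let $F$ be as in Theorem~\ref{thm:hasse}. Let $\nu$ be an integer for which $F(\bx)=\nu$ has a real solution and, for every prime $p$, a primitive solution in $\Z_p^n$. If $|\nu|$ is large enough in terms of $F$, then the equation has a solution in $\Z^n$.
\end{theorem}

In particular, let $f$ be any smooth form of degree $d\geq d_0(\varepsilon)$ in at least $d^{5/\varepsilon}$ variables. Then every large integer satisfying these local conditions is a sum of $\lceil d^{\varepsilon}\rceil$ values of $f$. Restricting $f$ to a line leads to about $d\log d$ values. See \S\ref{ss:waring} for the proof.

\subsection{Prime values}
Destagnol and Sofos~\cite{DS19} proved the Bateman--Horn conjecture for smooth forms of degree $d\geq3$ in more than $2^{d-1}(d-1)$ variables. For split forms we obtain its qualitative version in polynomially many variables.

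\begin{theorem}\label{thm:primes}
Let $F$ be as in Theorem~\ref{thm:hasse}. Assume that $F$ takes a positive value and that no prime divides all its values on $\Z^n$. Then the primes in $F(\Z^n)$ have positive lower density in the set of all primes.
\end{theorem}

This is proved in \S\ref{ss:primes}.

\subsection{Subsets of integers}
Pieropan asked how often a polynomial takes its values in a set of which only the counting function is known; see~\cite[\S1.4]{DS24}. Our last result shows that a sufficiently sparse set is almost always missed. It holds for all smooth forms, with no splitting and no relation between $n$ and $d$.

\begin{theorem}\label{thm:sparse}
Let $f$ be a smooth form of degree $d\geq2$ in $n$ variables and let
\[
0\leq h<\sqrt{2\min\{n,d\}}-\tfrac12 .
\]
There is $\delta>0$ such that for all $P\geq1$ and every set $\mathcal A$ of at most $P^h$ integers,
\[
\#\{\bx\in\Z^n\cap[-P,P]^n:\ f(\bx)\in\mathcal A\}\ll_{f,h}P^{n-\delta}.
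\]
In particular $f$ takes more than $P^h$ distinct values on $\Z^n\cap[-P,P]^n$ when $P$ is large.
\end{theorem}

Differencing gives such a statement only with $h$ of order $\log n$. The determinant method does better than Theorem~\ref{thm:sparse} when $d$ is extremely large in terms of $n$; see Salberger--Wooley~\cite{SW}. The proof, in \S\ref{ss:sparse}, again uses congruences between the values of $f$ on a line. It also contains a divisor argument related to Gallagher's larger sieve~\cite{Gal}.

\section{Proof of Theorems~\ref{thm:res} and~\ref{thm:general}}

For a form $f$ of degree $d$ and vectors $\by_1,\dots,\by_k$ we write $\bt\cdot\by=t_1\by_1+\cdots+t_k\by_k$ and
\begin{equation}\label{eq:taylor}
f(\bx+\bt\cdot\by)=\sum_{|\bi|\leq d}c_{\bi}(\bx)\,\bt^{\bi},
\end{equation}
where $\bi\in\Z_{\geq0}^k$ and $|\bi|=i_1+\cdots+i_k$. The coefficients with $|\bi|=d$ do not depend on $\bx$. Let
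\[
\mathcal I=\{\bi\in\Z_{\geq0}^k:|\bi|\leq d-1\},
\]
so that $\#\mathcal I=N$. We begin by choosing directions for which the other coefficients are independent. This is a variant, with fixed directions, of results of Harris--Mazur--Pandharipande~\cite{HMP} and Starr~\cite{Starr} on linear sections of smooth hypersurfaces.

\begin{lemma}\label{lem:dir}
Let $f$ be a smooth form of degree $d\geq2$ in $n$ variables, and let $\mathcal I'\subset\mathcal I$ satisfy $1\leq\#\mathcal I'\leq n$. There are $\by_1,\dots,\by_k\in\Z^n$ such that the Jacobian matrix of $(c_{\bi}(\bx))_{\bi\in\mathcal I'}$ has a minor of order $\#\mathcal I'$ that is not identically zero.
\end{lemma}

\begin{proof}
Regard $\bx,\by_1,\dots,\by_k$ as complex variables. For non-zero $\alpha\in\CC^{\mathcal I'}$, the equation
\[
\sum_{\bi\in\mathcal I'}\alpha_{\bi}\nabla_{\bx}c_{\bi}=\mathbf 0
\]
defines a cone $Z_\alpha\subset\CC^{n(k+1)}$. For $\bw\in\CC^k$ let $L_{\bw}$ be the $n$-dimensional subspace on which $\by_j=w_j\bx$ for all $j$. On $L_{\bw}$ we have
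\[
\sum_{\bi}\bt^{\bi}\,\nabla_{\bx}c_{\bi}=(\nabla f)(\bx+\bt\cdot\by)=(1+t_1w_1+\cdots+t_kw_k)^{d-1}\nabla f(\bx).
\]
So the equation of $Z_\alpha$ restricts to $g_\alpha(\bw)\nabla f(\bx)=\mathbf0$, where
\[
g_\alpha(\bw)=\sum_{\bi\in\mathcal I'}\alpha_{\bi}\,\frac{(d-1)!}{i_1!\cdots i_k!\,(d-1-|\bi|)!}\,\bw^{\bi}
\]
is a non-zero polynomial. Choose $\bw$ with $g_\alpha(\bw)\neq0$. Since $f$ is smooth, $Z_\alpha\cap L_{\bw}=\{\mathbf0\}$. Every component of the cone $Z_\alpha$ contains the origin, so $\dim Z_\alpha\leq nk$.

The union of the $Z_\alpha$, over the points $[\alpha]$ of a projective space of dimension $\#\mathcal I'-1<n$, is therefore contained in a proper subvariety of $\CC^{n(k+1)}$. Any integer point outside this subvariety supplies the required $\by_1,\dots,\by_k$.
\end{proof}

We now place ourselves in the setting of Theorem~\ref{thm:res}. Fix directions $\by_j$ as in Lemma~\ref{lem:dir} with $\mathcal I'=\mathcal I$, and let $J\in\Z[\bx]$ be a non-zero minor of order $N$. Let $\bX$ be a uniformly random element of
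\[
\{\bx\in\Z^n\cap P\mathcal B:\ \bx\equiv\ba\bmod W\}.
\]
This set has $\asymp P^n$ elements.

We write $\Ent(Y)$ for the Shannon entropy of a random variable $Y$, and $\Ent(Y\mid Z)=\Ent(Y,Z)-\Ent(Z)$. We use the following standard facts; see~\cite[Chapter 2]{CT}. Entropy is subadditive, also conditionally. It does not increase on conditioning or on applying a function. It lies between $-\log\max_y\mathbb P(Y=y)$ and the logarithm of the number of values of $Y$. Finally, if $Y,Y'$ take values in a set of size $K$ and their laws are within $\delta$ in total variation, then Fano's inequality, applied to a coupling, gives
\begin{equation}\label{eq:fano}
|\Ent(Y)-\Ent(Y')|\leq\log2+\delta\log K.
\end{equation}

\begin{lemma}\label{lem:complete}
Let $q\leq P$ be a power of a prime $\ell>\log P$. Then
\[
\Ent\bigl((c_{\bi}(\bX)\bmod q)_{\bi\in\mathcal I}\bigr)\geq N\log q-O(1).
\]
\end{lemma}

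\begin{proof}
Let $\mathcal E$ be the event $\ell\nmid J(\bX)$. For large $P$ the polynomial $J$ is non-zero modulo $\ell$, so $\mathbb P(\mathcal E)=1-O(1/\ell)$.

Prescribe the residues of all $c_{\bi}(\bx)$ modulo $q$. Prescribe also the residues of the $n-N$ coordinates of $\bx$ that do not index columns of $J$. By B\'ezout's theorem the resulting system has at most $d^N$ solutions modulo $\ell$ with $\ell\nmid J(\bx)$. By Hensel's lemma each lifts uniquely modulo $q$. Since $q\leq P$, every class in $(\Z/q\Z)^n$ has probability $O(q^{-n})$. Hence, conditionally on $\mathcal E$, each value of the vector in the lemma has probability $O(q^{-N})$. Its entropy is thus at least
\[
(1-O(1/\ell))(N\log q-O(1)).
\]
This suffices because $\log q<\ell$.
\end{proof}

The next lemma is the key step.

\begin{lemma}\label{lem:key}
Let $q$ be as in Lemma~\ref{lem:complete}, and let $M\leq P^{1-1/u}$ be a positive integer coprime to $q$. Then
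\[
\Ent\bigl(f(\bX)\bmod q\ \big|\ f(\bX)\bmod M^u\bigr)\geq\log q-\rho\log P-O(1).
\]
\end{lemma}

\begin{proof}
For each of the $N$ points $\bt\in\mathcal I$, let $U_{\bt}$ and $V_{\bt}$ be the residues modulo $M^u$ and modulo $q$, respectively, of
\begin{equation}\label{eq:shift}
f(\bX+WM\,\bt\cdot\by)=\sum_{|\bi|\leq d}(WM)^{|\bi|}c_{\bi}(\bX)\,\bt^{\bi}.
\end{equation}
Put $U=(U_{\bt})_{\bt\in\mathcal I}$ and $V=(V_{\bt})_{\bt\in\mathcal I}$.

The vector $U$ is determined by the residues of $c_{\bi}(\bX)$ modulo $M^{u-|\bi|}$ for $|\bi|<u$. Since
\[
\sum_{|\bi|<u}(u-|\bi|)=\sum_{j=0}^{u-1}\binom{j+k}{k}=\binom{u+k}{k+1}=N\rho,
\]
we obtain
\begin{equation}\label{eq:U}
\Ent(U)\leq N\rho\log P.
\end{equation}

On the other hand, $V$ determines $c_{\bi}(\bX)$ modulo $q$ for every $\bi\in\mathcal I$. Indeed, the terms of degree $d$ in~\eqref{eq:shift} are known. By Newton's interpolation formula, the coefficients of a polynomial of degree at most $d-1$ are linear combinations, over $\Z[1/(d-1)!]$, of its values on $\mathcal I$. For large $P$ the integer $(d-1)!\,WM$ is coprime to $q$, which proves the claim. Lemma~\ref{lem:complete} now gives
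\begin{equation}\label{eq:V}
\Ent(V)\geq N\log q-O(1).
\end{equation}

The vector $WM\,\bt\cdot\by$ is divisible by $W$ and has size $O(P^{1-1/u})$. Adding it to $\bX$ therefore changes the law of $\bX$ by $O(P^{-1/u})$ in total variation. Applying~\eqref{eq:fano} to $(U_{\bt},V_{\bt})$ and to $U_{\bt}$, with $K\leq P^{u}$, we find that $\Ent(V_{\bt}\mid U_{\bt})=\Ent(V_{\mathbf0}\mid U_{\mathbf0})+O(1)$. Consequently
\[
\Ent(V)\leq\Ent(U)+\sum_{\bt\in\mathcal I}\Ent(V_{\bt}\mid U_{\bt})
=\Ent(U)+N\,\Ent(V_{\mathbf0}\mid U_{\mathbf0})+O(1).
\]
Insert~\eqref{eq:U} and~\eqref{eq:V} and divide by $N$.
\end{proof}

To prove Theorem~\ref{thm:res}, apply Lemma~\ref{lem:key} for $j=1,\dots,u$ with
\[
q=m_j^u\leq P,\qquad M=m_1\cdots m_{j-1}\leq P^{1-1/u}.
\]
By the Chinese remainder theorem the conditional entropies add up to $\Ent(f(\bX)\bmod Q)$. Therefore
\[
\Ent(f(\bX)\bmod Q)\geq\log Q-u\rho\log P-O(1).
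\]
The left side is at most the logarithm of the number of values of $f(\bX)$ modulo $Q$, and Theorem~\ref{thm:res} follows.

\subsection{Proof of Theorem~\ref{thm:general}}
We first show that a sum of $r$ forms takes nearly $P^d$ values.

\begin{lemma}\label{lem:ranges}
Let $f_1,\dots,f_r$ be smooth forms of degree $d$, each in at least $N$ variables. Fix boxes $\mathcal B_j$, integer vectors $\ba_j$ and $W\in\N$. For large $P$, the sum $f_1(\bx_1)+\cdots+f_r(\bx_r)$ takes $\gg P^{d-\Delta}$ distinct values at integer points $\bx_j\in P\mathcal B_j$ with $\bx_j\equiv\ba_j\bmod W$, where
\[
\Delta=d\Bigl(1-\frac ud\Bigr)^r+d\rho .
\]
\end{lemma}

\begin{proof}
Put $P_1=P$. Given $P_j$, choose $u$ distinct primes $\ell_1,\dots,\ell_u$ in $(\frac12P_j^{1/(ud)},P_j^{1/(ud)}]$ and put
\[
\lambda_j=(\ell_1\cdots\ell_u)^u,\qquad Q_j=\lambda_j^d,\qquad P_{j+1}=P_j/\lambda_j .
\]
Then $Q_j\asymp P_j^u$ and $P_j\asymp P^{(1-u/d)^{j-1}}$. For large $P$ the primes exist, exceed $\log P_j$ and do not divide $W$.

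Write $\Lambda_j=\lambda_1\cdots\lambda_{j-1}=P/P_j$. We apply Theorem~\ref{thm:res} to $f_j$, with $P_j$ in place of $P$ and $m_i=\ell_i^d$. It provides a set $\mathcal Z_j$ of $\gg P_j^{u(1-\rho)}$ integer vectors $\bz\in P_j\mathcal B_j$, with $\Lambda_j\bz\equiv\ba_j\bmod W$, at which the values of $f_j$ are pairwise incongruent modulo $Q_j$. For $\bz_j\in\mathcal Z_j$ the points $\bx_j=\Lambda_j\bz_j$ satisfy the conditions of the lemma, and homogeneity gives
\[
\sum_{j=1}^rf_j(\bx_j)=f_1(\bz_1)+Q_1f_2(\bz_2)+\cdots+Q_1\cdots Q_{r-1}f_r(\bz_r).
\]
This integer determines $\bz_1$ through its residue modulo $Q_1$. After subtracting $f_1(\bz_1)$ and dividing by $Q_1$ it determines $\bz_2$, and so on. The number of distinct values is therefore
\[
\gg\prod_{j=1}^rP_j^{u(1-\rho)}\asymp P^{d(1-\rho)(1-(1-u/d)^r)}\geq P^{d-\Delta}.\qedhere
\]
\end{proof}

The remaining loss $P^{\Delta}$ is recovered from one further summand. Write $\e(z)=\exp(2\pi iz)$. We quote two estimates. The first is due to Wooley~\cite[Theorem 1.5]{Woo12}. If $g$ is a real polynomial of degree $d\geq2$ whose leading coefficient is within $q^{-2}$ of a reduced fraction with denominator $q$, then for every $\kappa>0$,
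\begin{equation}\label{eq:weyl}
\sum_{1\leq t\leq Y}\e(g(t))\ll_{d,\kappa}Y^{1+\kappa}\Bigl(\frac1q+\frac1Y+\frac q{Y^d}\Bigr)^{1/(2d(d-1))}.
\end{equation}
The second is due to Deligne~\cite[Th\'eor\`eme 8.4]{Del}. If a form $f$ of degree $d$ in $n$ variables has good reduction at $p$ and $p\nmid bd$, then
\begin{equation}\label{eq:deligne}
\Bigl|\sum_{\bx\bmod p}\e(bf(\bx)/p)\Bigr|\leq(d-1)^np^{n/2}.
\end{equation}

\begin{lemma}\label{lem:circle}
Let $f$ be a smooth form of degree $d\geq3$ in $n\geq3d$ variables. Let $\bze$ be a local datum for $f$, let $\eta>0$ and let $\Delta'<1/(12d^2)$. There is $\eta_0>0$ such that the following holds for all large $P$. Let $\mathcal U,\mathcal V$ be finite sets of at least $P^{d-\Delta'}$ integers each, such that every element of $\mathcal U+\mathcal V$ is $\eta_0$-close to $f(\bze)$. Then $f(\bx)\in\mathcal U+\mathcal V$ for some $\bx\in\Z^n$ that is $\eta$-close to $\bze$.
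\end{lemma}

\begin{proof}
For $p\in S$ let $\gamma_p$ be the least valuation of a coordinate of $\nabla f(\bze_p)$. It is finite because $f$ is smooth. Choose an integer $L>\max_p\gamma_p$ with $2^{-L}\leq\eta$. Put $W=\prod_{p\in S}p^L$ and take $\ba\in\Z^n$ with $\ba\equiv\bze_p\bmod p^L$ for $p\in S$. Let $w\geq0$ be a smooth function with $w(\bze_\infty)>0$, supported within $\eta$ of $\bze_\infty$ and away from the origin. Define
\[
T(\alpha)=\sum_{\bx\equiv\ba\bmod W}w(\bx/P)\,\e(\alpha f(\bx)),\qquad
\widehat{\mathcal U}(\alpha)=\sum_{m\in\mathcal U}\e(-\alpha m),
\]
and define $\widehat{\mathcal V}$ similarly. It is enough to show that
\begin{equation}\label{eq:integral}
\int_{\R/\Z}T(\alpha)\,\widehat{\mathcal U}(\alpha)\,\widehat{\mathcal V}(\alpha)\,\mathrm d\alpha\neq0.
\end{equation}
Put $R=P^{1/6}$. Let $\mathfrak M$ be the union of the disjoint arcs $|\alpha-b/q|\leq RP^{-d}$ with $q\leq R$ and $\gcd(b,q)=1$, and let $\mathfrak m$ be its complement.

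\emph{Minor arcs.} Fix $\by\in W\Z^n$ with $c=f(\by)\neq0$, and let $\alpha\in\mathfrak m$. Dirichlet's theorem gives a reduced fraction $b/q$ with
\[
q\leq P^d/R,\qquad |c\alpha-b/q|\leq R/(qP^d).
\]
We have $q>R/|c|$, since otherwise $\alpha\in\mathfrak M$. For each $\bx$, the polynomial $\alpha f(\bx+t\by)$ in $t$ has leading coefficient $c\alpha$. By~\eqref{eq:weyl}, its exponential sum over $1\leq t\leq Y$ is
\[
\ll P^{1+\kappa}R^{-1/(2d(d-1))}\ll P^{1-1/(12d^2)}
\]
uniformly for $Y\leq P$, if $\kappa$ is small enough. In $T(\alpha)$ replace $\bx$ by $\bx+t\by$ and average over $1\leq t\leq P$. Only $O(P^n)$ vectors $\bx$ contribute, and partial summation in $t$ removes the weight. Hence $T(\alpha)\ll P^{n-1/(12d^2)}$. By Cauchy's inequality and Parseval's identity, the contribution of $\mathfrak m$ to~\eqref{eq:integral} is
\begin{equation}\label{eq:minor}
\ll P^{n-1/(12d^2)}(\#\mathcal U\,\#\mathcal V)^{1/2}=o\bigl(P^{n-d}\,\#\mathcal U\,\#\mathcal V\bigr).
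\end{equation}

\emph{Major arcs.} Put
\[
E(b/q)=q^{-n}\sum_{\bz\bmod q}\e\Bigl(\frac bqf(\ba+W\bz)\Bigr),\qquad
I(\beta)=\int_{\R^n}w(\bx)\,\e(\beta f(\bx))\,\mathrm d\bx,
\]
and
\[
A_m(q)=\sum_{\substack{b\bmod q\\ \gcd(b,q)=1}}E(b/q)\,\e(-bm/q).
\]
The function $A_m$ is multiplicative. Split $T$ into classes modulo $qW$ and compare each sum with an integral. For $q\leq R$ and $|\beta|\leq R$ this gives
\[
T(b/q+\beta P^{-d})=(P/W)^nE(b/q)I(\beta)+O(P^{n-1}R^2).
\]
As $\mathfrak M$ has measure $O(R^3P^{-d})$, we have, uniformly in $m\in\Z$,
\begin{equation}\label{eq:major}
\int_{\mathfrak M}T(\alpha)\e(-\alpha m)\,\mathrm d\alpha
=\frac{P^{n-d}}{W^n}\sum_{q\leq R}A_m(q)\int_{-R}^RI(\beta)\,\e\Bigl(-\frac{\beta m}{P^d}\Bigr)\mathrm d\beta+O(P^{n-d-1/6}).
\end{equation}

The gradient of $f$ does not vanish on the support of $w$. So the image of the measure $w(\bx)\,\mathrm d\bx$ under $f$ has a smooth compactly supported density $\psi$, and $\psi(f(\bze_\infty))>0$. By Fourier inversion the integral over $\beta$ in~\eqref{eq:major} is $\psi(m/P^d)+o(1)$, uniformly in $m$.

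Let $p\in S$. As $\bz$ runs over $\Z_p^n$, the vector $\ba+W\bz$ is uniformly distributed on $\bze_p+p^L\Z_p^n$. Since $L>\gamma_p$, we can write
\[
f(\bze_p+p^L\bz)=f(\bze_p)+p^{L+\gamma_p}g(\bz),
\]
where $g\in\Z_p[\bz]$ reduces modulo $p$ to a non-zero linear form. By Hensel's lemma $g(\bz)$ is uniformly distributed on $\Z_p$. It follows that $A_m(p^j)=0$ for $j>L+\gamma_p$, and that
\[
\sum_{j\geq0}A_m(p^j)=p^{L+\gamma_p}\qquad\text{if } m\equiv f(\bze_p)\bmod p^{L+\gamma_p}.
\]

Now let $p\notin S$ and $p\nmid b$. Then $E(b/p^j)$ is the average of $\e(bf(\bx)/p^j)$ over all $\bx$ modulo $p^j$. We claim that
\[
|E(b/p^j)|\leq p^{-jn/d}.
\]
For $j=1$ this follows from~\eqref{eq:deligne}, because $p>d^6$ and $d\geq3$. For $j\geq2$ the vectors $\bx\not\equiv\mathbf0\bmod p$ contribute nothing, since $\nabla f(\bx)\not\equiv\mathbf0\bmod p$. The other vectors contribute $p^{-n}$ if $j\leq d$, and $p^{-n}E(b/p^{j-d})$ if $j>d$. The claim follows by induction. As $n\geq3d$, it gives $|A_m(p^j)|\leq p^{-2j}$.

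Thus $A_m(q)\ll q^{-2}$ uniformly in $m$. If $\eta_0$ is small enough and $m$ is $\eta_0$-close to $f(\bze)$, then $\psi(m/P^d)\gg1$ and
\[
\sum_{q\geq1}A_m(q)\geq\prod_{p\notin S}\Bigl(1-\frac1{p^2-1}\Bigr)\geq\frac12 .
\]
For such $m$ and large $P$, the real part of~\eqref{eq:major} is $\gg P^{n-d}$. Summing over all pairs in $\mathcal U\times\mathcal V$, we see that the contribution of $\mathfrak M$ to~\eqref{eq:integral} has real part $\gg P^{n-d}\,\#\mathcal U\,\#\mathcal V$. Together with~\eqref{eq:minor}, this proves~\eqref{eq:integral}.
\end{proof}

We can now prove Theorem~\ref{thm:general}. After relabelling, write $\bx=(\bx_0,\bx')$ and
\[
F(\bx)=f_0(\bx_0)+F'(\bx'),\qquad F'=G_1+G_2+G_3 .
\]
Here $f_0$ is one of the $2r+1$ large summands, each of $G_1,G_2$ is a sum of $r$ of the others, and $G_3$ is the sum of whatever remains. Every summand is smooth, and has good reduction wherever $F$ does.

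Let $v\in S\cup\{\infty\}$. Since $\nabla F(\bxi_v)\neq\mathbf0$, the level set of $F$ through $\bxi_v$ is a manifold of codimension $1$ near $\bxi_v$. The subspace $\bx_0=\mathbf0$ has larger codimension. We may therefore move $\bxi_v$ by at most $\eta/2$, without changing $F(\bxi_v)$, so that $\bxi_v=(\bze_v,\bxi_v')$ with $\bze_v\neq\mathbf0$.

By~\eqref{eq:cond}, the number $\Delta$ of Lemma~\ref{lem:ranges} is less than $1/(12d^2)$. Fix $\Delta'$ strictly between the two. Let $\eta_0$ be given by Lemma~\ref{lem:circle} for $f_0$, $\bze$, $\eta/2$ and $\Delta'$, and put $\eta'=\eta_0/2$.

Choose a small box $\mathcal B'$ around $\bxi'_\infty$, a high power $W'$ of $\prod_{p\in S}p$, and an integer vector $\ba'$ with $\ba'\equiv\bxi'_p\bmod W'\Z_p$ for all $p\in S$. By continuity we can do this so that every integer vector $\bx'\in P\mathcal B'$ with $\bx'\equiv\ba'\bmod W'$ is $\eta/2$-close to $\bxi'$, and has $F'(\bx')$ $\eta'$-close to $F'(\bxi')$. From now on $\bx'$ is restricted in this way.

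Let $P$ be large and let $\nu$ be $\eta'$-close to $F(\bxi)$. Fix the variables of $G_3$, and let $g_3$ be its value. Let $\mathcal U$ be the set of values of $\nu-g_3-G_1$, and let $\mathcal V$ be the set of values of $-G_2$. By Lemma~\ref{lem:ranges} both sets have at least $P^{d-\Delta'}$ elements. Each element of $\mathcal U+\mathcal V$ has the form $\nu-F'(\bx')$, and so is $\eta_0$-close to $f_0(\bze)$. Lemma~\ref{lem:circle} gives a vector $\bx_0$, which is $\eta/2$-close to $\bze$, such that $f_0(\bx_0)=\nu-F'(\bx')$ for one of the permitted $\bx'$. Then $F(\bx_0,\bx')=\nu$, and $(\bx_0,\bx')$ is $\eta$-close to the original datum. This proves Theorem~\ref{thm:general}.

\section{Applications}

\subsection{The proof of Theorem~\ref{thm:hasse}}\label{ss:hasse}
We first check that Theorem~\ref{thm:general} applies to $F$. Let $k=\lfloor4/\varepsilon\rfloor$ and fix $\theta$ with $4/(k+1)<\theta<\varepsilon$. Put
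\[
u=\lfloor d^{1-\theta}\rfloor,\qquad r=\Bigl\lceil\frac{4d\log d}{u}\Bigr\rceil .
\]
For large $d$ we have $2\leq u<d$, and
\[
\Bigl(1-\frac ud\Bigr)^r\leq d^{-4},\qquad \rho\ll_k d^{1-\theta(k+1)}=o(d^{-3}).
\]
Hence~\eqref{eq:cond} holds once $d\geq d_0(\varepsilon)$.

Let $n_1=n/d^{\varepsilon}$, so that $n_1\geq d^{4/\varepsilon}\geq\max\{N,3d\}$. Every summand of $F$ has at most $n_1$ variables. Collect the summands into groups, closing a group as soon as it has at least $n_1$ variables. Each group then has fewer than $2n_1$ variables, and fewer than $n_1$ variables are left over. So there are at least $(d^{\varepsilon}-1)/2$ groups. Since $r\ll d^\theta\log d$, this is at least $2r+1$ for large $d$. Regarding each group as a single summand, we obtain the hypotheses of Theorem~\ref{thm:general}.

Suppose now that $F=0$ has a non-trivial solution over every completion of $\Q$, and that such solutions are prescribed at finitely many places. Enlarge the set of places and scale the $p$-adic solutions to be integral. This gives a local datum $\bxi$ with $F(\bxi_v)=0$ for all $v\in S\cup\{\infty\}$. The integer $0$ is $\eta'$-close to $F(\bxi)$ for all $\eta'$ and $P$. Theorem~\ref{thm:general} therefore gives, for every $\eta>0$, an integer zero of $F$ that is $\eta$-close to $\bxi$. For small $\eta$ this zero is non-trivial, and the corresponding projective point is as near as we wish to each prescribed local point.

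\subsection{The proof of Theorem~\ref{thm:waring}}\label{ss:waring}
Replacing $F$ by $-F$ if necessary, we may assume that $\nu>0$, and we fix a real vector $\bxi_\infty$ with $F(\bxi_\infty)=1$. Let $S$ consist of the primes up to $d^6$ and the primes of bad reduction. The set
\[
\mathcal K=\prod_{p\in S}(\Z_p^n\setminus p\Z_p^n)
\]
is compact. By \S\ref{ss:hasse} we may apply Theorem~\ref{thm:general}, with $\eta=1$, to each $(\bxi_p)\in\mathcal K$. It yields numbers $\eta'$ and $P_0$ depending on that point. The neighbourhoods
\[
\{(\bz_p)\in\mathcal K:\ |F(\bz_p)-F(\bxi_p)|_p\leq\eta'\text{ for all }p\in S\}
\]
are open, so finitely many of them cover $\mathcal K$. Take $P=\nu^{1/d}$. The primitive local solutions of $F(\bx)=\nu$ give a point of $\mathcal K$, so $\nu$ is $\eta'$-close to $F(\bxi)$ for one of these finitely many data. It is therefore represented as soon as $P$ exceeds the corresponding values of $P_0$.

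\subsection{The proof of Theorem~\ref{thm:primes}}\label{ss:primes}
Take $S$ and $\bxi_\infty$ as in \S\ref{ss:waring}. For $p\in S$ choose $\bxi_p\in\Z_p^n$ with $p\nmid F(\bxi_p)$. Theorem~\ref{thm:general}, with $P=\nu^{1/d}$, shows that $F$ represents every large positive $\nu$ in a certain reduced residue class. The prime number theorem for arithmetic progressions finishes the proof.

\subsection{The proof of Theorem~\ref{thm:sparse}}\label{ss:sparse}
Put $m=\min\{n,d\}$ and $h_j=\max\{0,h-j\}$. Then
\begin{equation}\label{eq:hsum}
\sum_{j=0}^dh_j\leq\frac12\Bigl(h+\frac12\Bigr)^2<m.
\end{equation}
By Lemma~\ref{lem:dir} with $k=1$, there is $\by\in\Z^n$ such that $m$ of the coefficients of $f(\bx+t\by)$ have a non-zero Jacobian minor $J(\bx)$ of order $m$.

We may assume that all elements of $\mathcal A$ are $O(P^d)$. Let $\mathcal X$ be the set counted in the theorem. Suppose that $\#\mathcal X\geq P^{n-\delta}$, where $\delta>0$ is small and $P$ is large. We shall bound the number of polynomials $f(\bx+t\by)$ in two incompatible ways.

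Let $\mathcal T$ be the set of integer tuples $(\bx,t_0,\dots,t_d)$ in which the $t_j\in[1,P]$ are distinct and all $\bx+t_j\by$ lie in $\mathcal X$. Only $O(P^n)$ vectors $\bx$ can occur, and there are $\lfloor P\rfloor\#\mathcal X$ pairs $(\bx,t)$ with $t\in[1,P]$ and $\bx+t\by\in\mathcal X$. The tuples with a repeated $t_j$ number $O(P^{n+d})$. H\"older's inequality therefore gives
\begin{equation}\label{eq:T}
\#\mathcal T\gg P^{n+d+1-(d+1)\delta}.
\end{equation}
For a tuple in $\mathcal T$ and $0\leq j\leq d$, put
\[
D_j=\#\{z\in\mathcal A:\ z\equiv f(\bx+t_j\by)\bmod(t_j-t_i)\text{ for all }i<j\}.
\]
To sum $D_j$ over $\mathcal T$, fix the point $\bx+t_j\by\in\mathcal X$ and the integers $t_j,\dots,t_d$. The element $z=f(\bx+t_j\by)$ is counted for at most $P^j$ choices of $t_0,\dots,t_{j-1}$. For any other $z$, each $t_j-t_i$ divides a fixed non-zero integer of size $O(P^d)$. The divisor bound then leaves $O(P^{\delta/2})$ choices in all. Hence
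\[
\sum_{\mathcal T}D_j\ll P^{n+d+1-j}\bigl(P^j+P^{h+\delta/2}\bigr)\ll P^{n+d+1+h_j+\delta/2}.
\]
Comparing with~\eqref{eq:T}, we see that at least half of the tuples satisfy
\begin{equation}\label{eq:good}
D_j\leq P^{h_j+(d+2)\delta}\qquad(0\leq j\leq d).
\end{equation}
We can thus fix $t_0,\dots,t_d$ and a set $\mathcal X'$ of $\gg P^{n-(d+1)\delta}$ vectors $\bx$ whose tuples lie in $\mathcal T$ and satisfy~\eqref{eq:good}. After discarding $O(P^{n-1})$ vectors, we may assume that $J(\bx)\neq0$ on $\mathcal X'$.

Suppose that $\bx,\bx'\in\mathcal X'$ satisfy $f(\bx+t_i\by)=f(\bx'+t_i\by)$ for all $i<j$. Then for each such $i$,
\[
f(\bx'+t_j\by)\equiv f(\bx'+t_i\by)=f(\bx+t_i\by)\equiv f(\bx+t_j\by)\bmod(t_j-t_i).
\]
So $f(\bx'+t_j\by)$ is one of the integers counted by the quantity $D_j$ attached to $\bx$. A polynomial of degree at most $d$ is determined by its values at $t_0,\dots,t_d$. Choosing these values one at a time and using~\eqref{eq:good}, we find that the number of distinct polynomials $f(\bx+t\by)$ with $\bx\in\mathcal X'$ is at most
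\[
P^{h_0+\cdots+h_d+(d+1)(d+2)\delta}.
\]

On the other hand, fix such a polynomial and the $n-m$ coordinates of $\bx$ that do not index columns of $J$. By B\'ezout's theorem at most $d^m$ vectors $\bx$ with $J(\bx)\neq0$ remain. The number of distinct polynomials is therefore
\[
\gg P^{m-n}\,\#\mathcal X'\gg P^{m-(d+1)\delta}.
\]
For $\delta$ small enough in terms of $d$, $m$ and $h$, and $P$ large, the two bounds contradict~\eqref{eq:hsum}. This proves Theorem~\ref{thm:sparse}.

\begin{thebibliography}{99}

\bibitem{Birch} B.~J. Birch, Forms in many variables. \emph{Proc. Roy. Soc. London Ser. A} \textbf{265} (1962), 245--263.

\bibitem{Bro} T.~D. Browning, Rational points on cubic hypersurfaces that split off a form. \emph{Compos. Math.} \textbf{146} (2010), 853--885.

\bibitem{BP} T.~D. Browning and S. Prendiville, Improvements in Birch's theorem on forms in many variables. \emph{J. reine angew. Math.} \textbf{731} (2017), 203--234.

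\bibitem{BW} J. Br\"udern and T.~D. Wooley, On Waring's problem for larger powers. \emph{J. reine angew. Math.} \textbf{805} (2023), 115--142.

\bibitem{CT} T.~M. Cover and J.~A. Thomas, \emph{Elements of information theory}. Second edition, Wiley, 2006.

\bibitem{Del} P. Deligne, La conjecture de Weil. I. \emph{Publ. Math. IH\'ES} \textbf{43} (1974), 273--307.

\bibitem{DS19} K. Destagnol and E. Sofos, Rational points and prime values of polynomials in moderately many variables. \emph{Bull. Sci. Math.} \textbf{156} (2019), 102794.

\bibitem{DS24} K. Destagnol and E. Sofos, Averages of arithmetic functions over polynomials in many variables. arXiv preprint, September 2024.

\bibitem{DW} Y. Diao and L. Wurzinger, Forms and polynomial covers in many variables. arXiv:2611.33114.

\bibitem{Gal} P.~X. Gallagher, A larger sieve. \emph{Acta Arith.} \textbf{18} (1971), 77--81.

\bibitem{HMP} J. Harris, B. Mazur and R. Pandharipande, Hypersurfaces of low degree. \emph{Duke Math. J.} \textbf{95} (1998), 125--160.

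\bibitem{HL} M. Hase-Liu, Birch's theorem over function fields with quadratically many variables. arXiv:2608.27285.

\bibitem{HB} D.~R. Heath-Brown, The density of rational points on non-singular hypersurfaces. \emph{Proc. Indian Acad. Sci. Math. Sci.} \textbf{104} (1994), 13--29.

\bibitem{SW} P. Salberger and T.~D. Wooley, Rational points on complete intersections of higher degree, and mean values of Weyl sums. \emph{J. London Math. Soc.} \textbf{82} (2010), 317--342.

\bibitem{Starr} J.~M. Starr, Fano varieties and linear sections of hypersurfaces. arXiv preprint, 2006.

\bibitem{TZS} A. Ta-Shma, D. Zuckerman and S. Safra, Extractors from Reed--Muller codes. \emph{J. Comput. System Sci.} \textbf{72} (2006), 786--812.

\bibitem{TJ} A. Theorin Johansson, On the Hasse principle for a block-diagonal form and a form of lower degree. arXiv:2610.35639.

\bibitem{Vaughan} R.~C. Vaughan, \emph{The Hardy--Littlewood method}. Second edition, Cambridge University Press, 1997.

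\bibitem{Woo99} T.~D. Wooley, On Weyl's inequality, Hua's lemma, and exponential sums over binary forms. \emph{Duke Math. J.} \textbf{100} (1999), 373--423.

\bibitem{Woo12} T.~D. Wooley, Vinogradov's mean value theorem via efficient congruencing. \emph{Ann. of Math.} \textbf{175} (2012), 1575--1627.

\end{thebibliography}

\end{document}
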